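# Counting sets with a given sumset size, and the threshold in the Alon–Balogh–Morris–Samotij conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $e^{o(s)}$, the number of $s$-element sets $A\subset[n]$ with $|A+A|\le m$, for all parameters outside the window $n\asymp m\asymp s^2$. It follows that the bound conjectured by Alon, Balogh, Morris and Samotij has a sharp threshold at $m\log(ns^2/m^2)=s^2$. We also find the typical structure of these sets throughout the range of that conjecture, on both sides of the threshold. The main tools are a stability theorem for Freiman's lemma that is uniform in the dimension, and a randomized procedure for counting systems of additive relations.

## 1. Introduction

Let
$$\mathcal F=\mathcal F(n,s,m)=\{A\subset[n]:|A|=s,\ |A+A|\le m\}.$$
Asymptotic statements refer to arbitrary sequences of parameters with $s\to\infty$. Logarithms are natural, and "progression" means arithmetic progression.

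Every $s$-subset of a progression of length $\lceil m/2\rceil$ in $[n]$ belongs to $\mathcal F$. Alon, Balogh, Morris and Samotij [1] conjectured that
$$|\mathcal F|\le e^{o(s)}\binom{\lceil m/2\rceil}{s}\tag{1}$$
whenever $\log n=o(s)$ and $m=o(s^2)$. The following results were known.

- Green [10] began the study of $|\mathcal F|$. Green and Morris [11] proved (1) for $m=O(s)$; see [3] for finer results in that range.
- Campos [2] proved (1) for $m=o(s^2/\log^3n)$. He showed that almost every $A\in\mathcal F$ then has all but $o(s)$ of its elements in a progression of length $(1+o(1))m/2$. A construction of Morris, given in [2], shows that (1) can fail when $m\gg s^2/\log n$.
- Campos, Coulson, Serra and Wötzel [4] extended these results to sums of two sets. They asked whether the structure theorem holds for all $m=o(s^2)$.
- Liu, Mattos and Szabó [14] proved (1) and the structure theorem for $m=o(s^2/\log^2n)$. They raised the same question for $A+A$.
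- Campos, Dahia and Marciano [5] determined $|\mathcal F|$ up to $e^{o(s)}$ when $n\ge4m$ and $m\le s^{1+\alpha}$, for a small absolute constant $\alpha>0$.
- Coarser bounds, valid in arbitrary groups, were proved in [6].

### New results

Put
$$K=\frac ms,\qquad \theta=\log\frac n{K^2},\qquad \lambda=\frac{m\theta}{s^2}.$$
For $0\le t\le s-2$ let
$$\Delta_t=m-(t+2)s+\binom{t+2}2,\qquad L_t=s-t+\lfloor\Delta_t/2\rfloor .$$
Call $t$ *admissible* if $\Delta_t\ge0$.

For admissible $t$ there are two ways to build a member of $\mathcal F$. One can take $s-t$ points of a progression of length $L_t$ together with $t$ arbitrary points, as in [2, 5]. One can also take a union of $t+1$ progressions with a common difference. These two constructions give the correct count.

**Theorem 1.** Suppose that $2s-1\le m\le\min\{n,\binom{s+1}2\}$ and $\theta\to\infty$. Then
$$|\mathcal F|=e^{o(s)}\max_{t\text{ admissible}}\ n^2\binom nt\binom{\max(L_t,s)}{s-t}.$$

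Since $e^\theta=(n/m)(s^2/m)$, the condition $\theta\to\infty$ holds as soon as $m=o(s^2)$ or $m=o(n)$. There is no upper bound on $n$.

Let $\psi(\lambda)=0$ for $\lambda\le1$, and $\psi(\lambda)=\lambda-1-\log\lambda$ for $\lambda\ge1$.

**Theorem 2.** Suppose that $\log n=o(s)$, $m=o(s^2)$ and $2s-1\le m\le n$.

(a) We have
$$|\mathcal F|=\binom{\lceil m/2\rceil}{s}\exp\big((1+o(1))\psi(\lambda)s+o(s)\big).$$
In particular, (1) holds if and only if $\limsup\lambda\le1$.

(b) Let $L^*=\frac12\min\{m,\,s^2/\theta\}$. Almost every $A\in\mathcal F$ has all but $o(s)$ of its elements in a progression of length $(1+o(1))L^*$. For fixed $\varepsilon>0$ and any $g=o(s)$, almost no $A\in\mathcal F$ has all but $g$ of its elements in a progression of length at most $(1-\varepsilon)L^*$.

Part (a) closes the logarithmic gap left in [14] and gives the exact constant. Part (b) answers the structural question for $A+A$ in the whole range of the conjecture. Above the threshold, the typical progression is shorter than $m/2$ by the factor $\lambda$.

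If $n<m<2n$ and $m=o(s^2)$, then (a) and monotonicity in $n$ give $|\mathcal F|=e^{o(s)}\binom{\lceil m/2\rceil}s$. For $m\ge2n$ the sumset condition is vacuous. So the only case of the counting problem left open is $n\asymp m\asymp s^2$. We do not treat the two-set version.

The geometric ingredient is the following theorem. A *quadruple* is a solution of $a+b=a'+b'$. It is *nontrivial* if $\{a,b\}\ne\{a',b'\}$. The *Freiman dimension* of $A$ is the largest affine dimension of a set Freiman 2-isomorphic to $A$.

**Theorem 3.** There is an absolute constant $C$ with the following property. Let $A$ be a set of $s$ points in a rational vector space, each lying in a nontrivial quadruple of $A$. Let $d$ be its Freiman dimension, and write
$$|A+A|=(d+1)s-\binom{d+1}2+\Delta .$$
Then $A$ is a disjoint union of at most $d+C\sqrt{s(s+\Delta)/d}$ progressions with a common difference.

Freiman's lemma says that $\Delta\ge0$, with equality for $d$ generic progressions with a common difference. For structure theorems with $d$ fixed, see [18]. Theorem 3 allows $d$ to be linear in $s$.

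### Method

Following Green [10], we count systems of additive relations and then their realizations in $[n]$. Points that lie in no relation are removed first. If the remainder has large dimension, Theorem 3 makes it cheap to describe. Otherwise we describe a small sample, and use it to build a container for almost all other points.

The relations are found by a random process modelled on Karger's contraction argument [12]. Each relation costs roughly a factor equal to the size of the sumset. Thus a point of the sample costs only a constant factor more than any other point, and no logarithm is lost.

## 2. Tools

All sets are finite subsets of rational vector spaces. For a finite set, $\dim$ means affine dimension. A *flat* is an affine subspace. We use four published results.

**(F)** Freiman [8]. If $|H+H|\le3|H|-4$, then $H$ lies in a progression of length $|H+H|-|H|+1$.

**(R)** Ruzsa [16]. If $|Y|\ge|Z|$ and $\dim(Y+Z)=k$, then $|Y+Z|\ge|Y|+k|Z|-\binom{k+1}2$.

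**(P)** Gowers, Green, Manners and Tao [9, Theorem 1.3]. If $|X+X|\le\kappa|X|$, then some $X'\subset X$ has $|X'|\ge\kappa^{-O(1)}|X|$ and $\dim X'=O(\log\kappa)$.

**(S)** Shao [17, Theorem 1.1]. For $\zeta\in(0,1/2)$ there is $\alpha>0$ with the following property. Suppose that $|S|\le|Q|/\zeta$, and that all but at most $\alpha|Q|^2$ ordered pairs from $Q$ have their sum in $S$. Then some $H\subset Q$ has $|Q\setminus H|\le\zeta|Q|$ and $|H+H|\le|S|+\zeta|Q|$. (Intersect the two sets supplied by Shao's theorem.)

Write $(\ell)_b=\ell(\ell-1)\cdots(\ell-b+1)$. From $\log(1+x)\le\sqrt x$ we get
$$\prod_{i=1}^b(1+x/i)\le e^{2\sqrt{xb}}.\tag{2}$$
For integers $1\le b\le\ell\le\ell'$ we have
$$(\ell)_b\ge(\ell/e)^b,\qquad (\ell'/\ell)^b\le\frac{(\ell')_b}{(\ell)_b}\le e^{2b\sqrt{\ell'/\ell-1}}.\tag{3}$$
The last bound follows from (2), because $\ell-b+i\ge i\ell/b$ for $i\le b$. We also use $\binom s{a+b}\le\binom sa\binom sb$.

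## 3. Stability in Freiman's lemma

For a nonempty set $X$ of dimension $d$, define
$$\Delta(X)=|X+X|-(d+1)|X|+\binom{d+1}2,\qquad \nu(X)=|X|-d-1,$$
and let $p_X(u)=|X\cap(X+u)|$. Note that $\nu$ is monotone under inclusion.

**Lemma 4.** Deleting a vertex of $\operatorname{conv}X$ does not increase $\Delta$. If the deletion lowers the dimension, $\Delta$ is unchanged. Consequently:

- $\Delta(Y)\le\Delta(X)$ whenever $\emptyset\ne Y=X\cap\operatorname{conv}Y$;
- $\Delta(X)\ge0$, and hence $|X+X|\ge(d+1)|X|/2$.

*Proof.* Translate so that the vertex is $0$, and let $X'=X\setminus\{0\}$. If $\dim X'=d-1$, exactly $|X|$ sums are lost, so $\Delta$ is unchanged.

Suppose that $\dim X'=d$. Some linear functional is positive on $X'$, so every element of $X'$ is a sum of elements of $X'\setminus(X'+X')$. There are therefore at least $d$ such elements. Together with $0$ they give $d+1$ lost sums.

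For the consequences, repeatedly delete a vertex outside $\operatorname{conv}Y$, and note that a single point has $\Delta=0$. ∎

**Lemma 5.** Let $\dim X=d$, and let $h$ be an affine function such that $Y=\{x\in X:h(x)=0\}$ has dimension $d-1$. Put $\nu=\nu(Y)=|Y|-d$.

(a) Suppose that $h\ge0$ on $X$, and that $h$ takes its least positive value at two distinct points $y,y'\in X$. Then $\Delta(X)-\Delta(Y)\ge\nu+1-p_Y(u)$ for some nonzero multiple $u$ of $y'-y$.

(b) Let $V$ be a linear subspace such that $p_X(u)\le\nu/2$ for all $u\notin V$. Then either $X\setminus Y$ lies in one coset of $V$ and $h$ is constant on it, or
$$\Delta(X)-\Delta(Y)\ge\nu/2-(\dim V+1)^2 .$$

*Proof.* For $Y\subsetneq X'\subset X$ we have
$$\Delta(X')-\Delta(Y)=|X'+X'|-|Y+Y|-|Y|-(d+1)|X'\setminus Y|+d.\tag{4}$$

(a) Let $y+u$ be the first point of $X$ after $y$ on the segment from $y$ to $y'$. Put $X'=Y\cup\{y,y+u\}$. Then $X'=X\cap\operatorname{conv}X'$, and $|X'+X'|=|Y+Y|+2|Y|-p_Y(u)+3$. Apply (4) and Lemma 4.

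(b) If $h$ takes both signs, delete vertices until exactly one point remains on each side of $Y$. The resulting set has at least $2|Y|+2$ sums outside $Y+Y$, so (4) is at least $\nu$. We may therefore assume $h\ge0$.

Let $Z\subset X$ be the set on which $h$ takes its least positive value. If $Z$ is not contained in a coset of $V$, apply (a). So assume that it is, and put $k=\dim Z\le\dim V$. If $X=Y\cup Z$, the first alternative holds. Otherwise, delete highest vertices until we reach $X'=Y\cup Z\cup\{v\}$, with $v$ higher than $Z$.

Let $Y_0=Y\cap\operatorname{aff}(Z+Z-v)$. No element of $v+(X'\setminus Y_0)$ is a sum of two elements of $Y\cup Z$. Hence
$$\Delta(X')-\Delta(Y)\ge\Delta(X')-\Delta(Y\cup Z)\ge|Z|+|Y\setminus Y_0|-d .$$
This suffices if $|Y_0|\le|Z|$. It also suffices if $|Z|\ge\nu/2$, because $|Y\setminus Y_0|\ge d-1-k$.

In the remaining case, split $Y$ into classes modulo the direction space of $Z$. One class is $Y_0$, and there are at least $d-1-k$ others. Apply (R) to $Y_0$, and the bound $|Y_i+Z|\ge|Y_i|+|Z|-1$ to each other class $Y_i$. This gives
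$$|Y+Z|\ge|Y|+(d-1)(|Z|-1)-k^2 .$$
The sets $Y+Y$, $Y+Z$ and $v+X'$ are disjoint, since they lie at different heights. So (4) is at least
$$|Y+Z|-d|Z|\ge\nu-|Z|-k^2\ge\nu/2-k^2 .\qquad∎$$

**Lemma 6.** Suppose that $|X|=s$ and $|X+X|\le\kappa s$, where $\kappa\ge2$. For $\eta\in(0,1]$, the vectors $u$ with $p_X(u)\ge\eta s$ span a space of dimension $O(\eta^{-1}\log\kappa)$.

*Proof.* We first recall that for linearly independent $u_1,\dots,u_k$ and any finite $Y$,
$$\sum_ip_Y(u_i)\le|Y|\log_2|Y|.\tag{5}$$
To see this, split $Y$ by a hyperplane that separates some pair $y,y+u_i\in Y$ and is parallel to every other $u_j$. The separated pairs form a matching, so their number is at most the size of the smaller part. Now (5) follows by induction.

Take $X'$ from (P), and let $V_0$ be its direction space. Since $|X+X'|\le\kappa s$, the set $X$ meets at most $\kappa^{O(1)}$ cosets of $V_0$. Let $f(y)$ be the number of points of $X$ in the coset $y$.

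Suppose that $u_1,\dots,u_k$ are independent modulo $V_0$ and satisfy $p_X(u_i)\ge\eta s$. Apply (5) to each level set $\{f\ge j\}$ and sum over $j\ge1$:
$$k\eta s\le\sum_i\sum_y\min\{f(y),f(y+u_i)\}=O(s\log\kappa).$$
As $\dim V_0=O(\log\kappa)$, the lemma follows. ∎

The next proof is in the spirit of the clustering argument in [7]. For related work on additive energy and dimension, see [15].

**Lemma 7.** Let $\beta=10^{-4}$, and let $d$ be sufficiently large. If $|X|=s$ and $|X+X|\le3ds$, then some flat of dimension at most $d/4$ contains at least $\beta s$ points of $X$.

*Proof.* Suppose not. Put $k=\lfloor d/8\rfloor$, and let $V$ be spanned by the vectors $u$ with $p_X(u)\ge\beta s/2$. By Lemma 6, $\dim V\le d/8$. So the $k$ largest classes of $X$ modulo $V$ contain fewer than $\beta s$ points in total. Discard them. Every remaining class has at most $\beta s/k$ points.

We process the remaining points one at a time. Let $Y$ be the set of unprocessed points, and suppose that $\dim Y\ge k$. The orthogonal projection $P$ of $\mathbb R^Y$ onto the affine functions has trace greater than $k$. So $P_{aa}\ge k/s$ for some $a\in Y$. The affine function $h_a=P1_{\{a\}}/P_{aa}$ satisfies
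$$h_a(a)=1,\qquad\sum_{y\in Y}h_a(y)^2=1/P_{aa}\le s/k .$$
Declare $a$ adjacent to each $y\in Y$ with $|h_a(y)|\ge1/3$, including $a$ itself. There are at most $9s/k$ such points. Mark $a$ as processed.

When this stops, at least $(1-2\beta)s$ points have been processed. At most $18s^2/k$ ordered pairs are adjacent. So the set $\Pi$ of nonadjacent ordered pairs of processed points has size at least $s^2/2$. By Cauchy–Schwarz, there are at least $s^3/(12d)$ quadruples $a+b=a'+b'$ with $(a,b),(a',b')\in\Pi$.

If $a$ is the first of these four points to be processed, then $1=h_a(a')+h_a(b')-h_a(b)$. Hence $a$ is adjacent to $a'$ or $b'$. By symmetry, $a$ is adjacent to $a'$ in at least a quarter of all these quadruples.

Given $a$ and $a'$, there are at most $p_X(a-a')$ choices for $(b,b')$. Separating the cases $a-a'\notin V$ and $a-a'\in V$, we get
$$\frac{s^3}{48d}\le\frac{18s^2}k\cdot\frac{\beta s}2+\frac{\beta s^2}k\cdot s\le\frac{90\beta s^3}d,$$
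which is false. ∎

**Proof of Theorem 3.** Replace $A$ by an isomorphic set $X$ of dimension $d$. Every function $X\to\mathbb Q$ that respects all quadruples is affine, since otherwise its graph would be an isomorphic set of larger dimension.

Put $\Lambda=1+\Delta/s$. We must find at most $d+Cs\sqrt{\Lambda/d}$ progressions. Single points are progressions, so we may assume that $d/\Lambda$ exceeds a large absolute constant. In particular, $|X+X|\le3ds$.

*Absorbing a quadruple.* A *section* is a nonempty intersection of $X$ with a flat. Given a section and a nontrivial quadruple not contained in it, adjoin the four points one at a time. After each point, pass to the smallest section containing the result. This raises the dimension by at most 3.

Let $Y\subsetneq Y'$ be the last proper extension made, and let $h$ be an affine function whose zero set in $Y'$ is $Y$. Then $h$ does not vanish on the whole quadruple. The two sides of the quadruple are disjoint, so $h$ is nonzero at two distinct points of it. Thus each absorption increases $\nu$ by at least 1.

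*A starting section.* Put $\beta'=\beta/13$. There is a section of dimension at most $d/4$ with $\nu\ge\beta's$. If $d\le\beta s$, this follows from Lemma 7. Otherwise, start from one point and absorb $\lfloor d/12\rfloor$ quadruples.

*Many classes have affine indicators.* Let $V$ be spanned by the vectors $u$ with $p_X(u)\ge\beta's/2$. Then $\dim V=O(\log d)$. Call a quadruple *essential* if neither of $a,b$ is congruent modulo $V$ to either of $a',b'$. Every other quadruple is trivial modulo $V$.

Beginning with the starting section, absorb essential quadruples for as long as possible. Apply Lemma 5(b) to the last extension $Y\subset Y'$ of each absorption. If $h$ is constant on $Y'\setminus Y$, then this set contains a point from each side of the quadruple, so it does not lie in one coset of $V$. Hence the second alternative holds, and $\Delta(\cdot)$ increases by at least $\beta's/4$.

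By Lemma 4 there are at most $4\Lambda/\beta'$ absorptions. So all essential quadruples lie in a flat $F$ with $F+V=F$ and
$$\dim F\le d/4+12\Lambda/\beta'+\dim V\le d/2 .$$
At least $d/2$ classes of $X$ modulo $V$ lie outside $F$. The indicator of each such class respects every quadruple, and so is affine. Each such class has at least two points, since every point lies in a nontrivial quadruple.

*Removing these classes.* Put $j=\lceil\sqrt{\Lambda d}\,\rceil$, and let $Z_1,\dots,Z_j$ be the $j$ smallest of these classes. Their total size is at most $2js/d<\beta's/4$. Let $X_i=X\setminus(Z_1\cup\dots\cup Z_i)$.

Each of the vectors chosen to span $V$ is still a difference of two points of $X_j$. Hence $\dim X_{i-1}=\dim X_i+1$. Put $p=\max_{u\ne0}p_X(u)$. Lemma 5(a), with $h=1_{Z_i}$, gives
$$\Delta(X_{i-1})-\Delta(X_i)\ge s-2js/d-d-p .$$
Summing over $i$, we obtain
$$s-p\le d+2js/d+\Delta/j\le d+5s\sqrt{\Lambda/d}.$$
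Finally, for any $u\ne0$, the set $X$ splits into exactly $s-p_X(u)$ maximal progressions with difference $u$. ∎

## 4. Patterns and guessing

Let $\mathbf e_1,\dots,\mathbf e_s$ be the standard basis of $\mathbb Q^s$. A *pattern* on $[s]$ is a subspace $W\subset\mathbb Q^s$ that is spanned by vectors of the form $\mathbf e_i+\mathbf e_j-\mathbf e_k-\mathbf e_l$ and contains no $\mathbf e_i-\mathbf e_j$ with $i\ne j$.

For any subspace $U\subset W$, put
$$X_U=\{\mathbf e_i+U:i\in[s]\},\qquad\sigma(U)=|X_U+X_U| .$$
The set $X_U$ has $s$ points and dimension $s-1-\dim U$. The Freiman dimension of $X_W$ equals its dimension.

We say that $W$ has *type* $(t,\Delta)$ if $\dim X_W=t+1$ and $\Delta(X_W)=\Delta$. For a type we always write
$$r=s-t,\qquad L=r+\lfloor\Delta/2\rfloor,\qquad R=L/r .$$
Thus $\dim W=r-2$, and the type determines $\sigma(W)$.

For $0<\gamma\le1$, call $W$ *$\gamma$-stable* if
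$$\sigma(U)\ge\sigma(W)+\gamma s\dim(W/U)\quad\text{for every subspace }U\subset W .$$
Every pattern is $(1/s)$-stable, because adding a missing generator to $U$ merges at least two sums.

We count patterns by randomized procedures that do not know $W$. For each target $W$, we declare certain guesses *correct*. A guess has *cost* $x$ if, given any correct history leading to it, it is correct with probability at least $1/x$. Costs multiply along a run.

Suppose that every correct run outputs $W$ and has cost at most $x$. By backward induction, the procedure outputs $W$ with probability at least $1/x$. So a given procedure can guess at most $x$ patterns at cost $x$.

**Lemma 8.** Let $W$ be $\gamma$-stable, with $\sigma(W)=M$. Given a subspace $U\subset W$ of known codimension $j$, one can guess $W$ at cost
$$M^j\,\gamma^{-\min(j,\,4M/s)}\prod_{i=1}^j\Big(1+\frac{4M}{is}\Big)\ \le\ M^j\gamma^{-4M/s}e^{4\sqrt M}.$$

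*Proof.* Pick two independent uniform elements of $X_U+X_U$, and add their difference to $U$. The guess is correct if they are distinct but agree modulo $W$. By Cauchy–Schwarz, this has probability at least $1/M-1/\sigma(U)$. So its cost is
$$M\Big(1+\frac M{\sigma(U)-M}\Big).$$
Let $i$ be the current codimension. Stability gives $\sigma(U)-M\ge\gamma is$. If $i>4M/s$, then Lemma 4 gives $\sigma(U)-M\ge is/2-M\ge is/4$. Multiply these costs for $i=j,\dots,1$, and use (2). ∎

We also need a container lemma in the style of Kleitman and Winston [13].

**Lemma 9.** For $\zeta\in(0,1/2)$ there is $\delta>0$ with the following property. If $|S|,|Q|\le M$, then there is a family of at most $(M+1)^{1/\delta}$ pairs of sets $(H,Z)$, each satisfying
$$|H+H|\le|S|+\zeta M,\qquad|Z|\le\zeta M,$$
such that the following holds. If $Y\subset Q$ and at most $\delta|Y|^2$ ordered pairs from $Y$ have their sum outside $S$, then $|Y\setminus(H\cup Z)|\le\zeta|Y|$ for some pair in the family.

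*Proof.* Take $\alpha$ from (S). Say that two elements *conflict* if their sum is outside $S$. Call $y\in Y$ *typical* if it conflicts with at most $\sqrt\delta|Y|$ elements of $Y$. All but at most $\sqrt\delta|Y|$ elements of $Y$ are typical.

We shrink $Q$ repeatedly. If $|Q|\le\zeta M$, stop with $H=\emptyset$ and $Z=Q$. Otherwise, if $Q$ has at most $\alpha|Q|^2$ conflicting pairs, stop with $H$ given by (S) and $Z=Q\setminus H$.

If neither holds, let $Q'$ be the set of elements of $Q$ that conflict with at least $\alpha|Q|/2$ elements of $Q$. Then $|Q'|\ge\alpha|Q|/2$. If $Q'$ contains a typical $y\in Y$, delete from $Q$ all elements that conflict with $y$. If not, delete $Q'$.

Each step has at most $M+1$ possible outcomes, shrinks $Q$ by a factor $1-\alpha/2$, and deletes at most $\sqrt\delta|Y|$ elements of $Y$. There are at most $k=\lceil2\alpha^{-1}\log(1/\zeta)\rceil$ steps. So $\delta=(\zeta/k)^2$ works. ∎

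## 5. Counting patterns

Call a pattern $W$ *$(\varepsilon,c)$-regular* if both of the following hold:

- some progression of length at most $(1+\varepsilon)L$ contains all but at most $\varepsilon s$ points of $X_W$;
- no progression of length at most $(1-\varepsilon)L$ contains all but at most $cs$ points of $X_W$.

**Proposition 10.** For $\varepsilon\in(0,1)$ and $C_0\ge1$ there is $c>0$ such that the following holds for large $s$. Fix a type whose sumset size $M$ satisfies $M\le C_0L$ and $M\le cs^2$. Put $E_0=\gamma^{-4M/s}(L)_r$.

(a) There are at most $e^{\varepsilon s}E_0$ patterns of this type that are $\gamma$-stable.

(b) If $\Delta\ge\varepsilon s$, at most $e^{-cs}E_0$ of them fail to be $(\varepsilon,c)$-regular.

*Proof.* Choose constants $\eta,\xi,\zeta,\delta,c$ in this order, each sufficiently small in terms of $\varepsilon$, $C_0$ and the earlier ones, with $\delta$ as in Lemma 9. In this proof, $o(1)$ denotes a quantity that can be made arbitrarily small by taking $c$ small and $s$ large.

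Lemma 4 gives $t\le2M/s=o(s)$, so $L=s+\Delta/2-o(s)$. Put $b=\lfloor(1-2\eta)s\rfloor$ and $x_i=\mathbf e_i+W$.

**How each procedure ends.** Suppose that we have guessed a set $T^*$ of $o(s)$ indices and a subspace $U^*\subset W$ supported on $T^*$, at cost $e^{o(s)}M^{\dim U^*}$. We then guess a set $I$ of $b$ indices outside $T^*$. For each $i\in I$ we guess an element of $\mathbb Q^{T^*}/U^*$ that is congruent to $\mathbf e_i$ modulo $W$. Let $G$ be the total cost of these last $b$ guesses.

We now know a subspace of $W$ of dimension $\dim U^*+b$. We finish with Lemma 8. The total cost is at most
$$e^{o(s)}\binom sb\,G\,M^{r-b}\gamma^{-4M/s}\ \le\ e^{\sqrt\eta\,s}\,\frac G{(L)_b}\,E_0 .\tag{6}$$
Here we used $L-b\ge\eta L$, which by (3) gives $M^{r-b}\le(eC_0/\eta)^{3\eta s}(L-b)_{r-b}$.

**Step 1: a robust dimension.** A similar device is used in [5]. Put $k^*=\lceil4C_0\rceil$. Let $k$ be the least integer in $[1,k^*)$ such that some flat of dimension at most $k$ contains all but at most $\eta2^{-k}s$ points of $X_W$. Let $B$ be the set of indices of the points in that flat. If there is no such integer, put $k=k^*$ and $B=[s]$.

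Write $X(B)=\{x_i:i\in B\}$. Then $|B|\ge(1-\eta/2)s$. Since $4\xi\le\eta2^{-k^*}$, every flat containing all but at most $4\xi s$ points of $X(B)$ has dimension at least $k$. The procedure will not need to know $B$.

**Step 2: a sample.** For $T\subset B$, let $\Sigma=\{\mathbf e_u+\mathbf e_v:u,v\in T\}$. Call $(i,j)\in B^2$ *good* if $\mathbf e_i+\mathbf e_j$ is congruent modulo $W$ to some $z_{ij}\in\Sigma$, and *bad* otherwise.

Include each element of $B$ in $T$ independently with probability $p=(M/s^2)^{1/4}$. A sum with $w$ ordered representations in $X(B)$ is missed with probability at most $e^{-p^2w/2}$. As $we^{-p^2w/2}\le p^{-2}$, the expected number of bad pairs is at most $M/p^2=p^2s^2$.

So there is a set $T$ of size $o(s)$ with $o(s^2)$ bad pairs. After adding one index, we may assume that some $i_0\in T$ lies in only $o(s)$ bad pairs. Guess $T$ and $i_0$, at cost $e^{o(s)}$.

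Fix a choice of $z_{ij}$ for every good pair. Let $B'$ be the set of $i\in B\setminus T$ for which $(i,i_0)$ is good. For $i\in B'$ put $f_i=z_{ii_0}-\mathbf e_{i_0}$. Then $f_i\in\mathbb Q^T$ and $f_i\equiv\mathbf e_i\pmod W$.

**Step 3: relations on the sample.** We grow a subspace $U\subset W\cap\mathbb Q^T$, starting from $0$. Let $\Sigma_U$ denote the image of $\Sigma$ modulo $U$. There are two loops. Before each round we guess, at cost 2, whether the current loop has ended.

The first loop runs while $|\Sigma_U|>(1+\zeta)|\Sigma_W|$. As in Lemma 8, we guess two distinct elements of $\Sigma_U$ that agree modulo $W$, and add their difference to $U$. Each round costs at most $2M/\zeta$. Afterwards,
$$|\Sigma_U|\le(1+\zeta)|X(B)+X(B)|\le2M .$$

Call a good pair $(i,j)\in B'\times B'$ *unexplained* if $f_i+f_j-z_{ij}\notin U$. The second loop runs while more than $\delta s^2/2$ pairs are unexplained. It keeps a set $J$ of used indices, initially empty.

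In each round we guess an unexplained pair of distinct indices $i,j\notin J$, together with the images of $z_{ii_0}$, $z_{ji_0}$ and $z_{ij}$ in $\Sigma_U$. We add $f_i+f_j-z_{ij}$ to $U$, and add $i,j$ to $J$.

Every round of either loop increases $\dim U$. So there are at most $|T|$ rounds, and $|J|=o(s)$. Hence at least $\delta s^2/4$ pairs are available in each round of the second loop, and the round costs at most $(4/\delta)(2M)^3$.

Put $T^*=T\cup J$ and $U^*=U+\operatorname{span}\{\mathbf e_i-f_i:i\in J\}$. Both are known to the procedure. A round of the first loop contributes 1 to $\dim U^*$, and a round of the second contributes 3. So the cost so far is at most $e^{o(s)}M^{\dim U^*}$.

**Step 4: a container.** For $i\in B'\setminus J$, put $y_i=f_i+U$. These points are distinct, because the natural map $\pi:\mathbb Q^T/U\to\mathbb Q^s/W$ sends $y_i$ to $x_i$. They form a set $Y\subset Q:=\Sigma_U-\mathbf e_{i_0}$. At most $\delta s^2/2+o(s^2)\le\delta|Y|^2$ pairs from $Y$ have their sum outside $\Sigma_U$.

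Apply Lemma 9 with $S=\Sigma_U$ and with $2M$ in place of $M$. Guess the pair $(H,Z)$ for $Y$, at cost $e^{o(s)}$.

Suppose first that $|Y\cap Z|\ge\xi s$. Take $I\subset B'\setminus J$ to include $\lceil\xi s\rceil$ indices with $y_i\in Z$. Guess which indices these are, guess their $y_i$ from $Z$, and guess the other $y_i$ from $Q$. Then
$$G\le2^s\zeta^{\xi s}(2M)^b\le2^{-s}(L)_b.\tag{7}$$

Otherwise $y_i\in H$ for all but at most $4\xi s$ indices $i\in B$. We guess $b$ of these distinct points from $H$, so $G=(|H|)_b$. By Step 1, $\dim H\ge k$. Lemma 4 now gives
$$(k+1)|H|-\binom{k+1}2\le|H+H|\le|X(B)+X(B)|+3\zeta M.\tag{8}$$
If $k=k^*$, this implies $|H|\le L/2$. If $k<k^*$, then Lemma 4 gives $|X(B)+X(B)|\le(k+1)s+\Delta$, and so
$$|H|\le s+\frac\Delta{k+1}+2\zeta M.\tag{9}$$
In either case $|H|\le(1+\eta)L$, and (3) gives $G\le e^{2\sqrt\eta\,s}(L)_b$. Together with (6) and (7), this proves (a).

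**Step 5: regularity.** Assume that $\Delta\ge\varepsilon s$. By (6), the patterns covered by (7) are few enough for (b). The same holds for those with $|H|\le(1-\varepsilon/10)L$, since then $G\le e^{-\varepsilon b/10}(L)_b$.

For every other pattern $k=1$. This follows from (9), because $s+\Delta/3\le(1-\varepsilon/9)(s+\Delta/2)$. Then (8) gives $|H+H|\le(2+\eta)L\le3|H|-4$. By (F), $H$ lies in a progression of length at most $(1+\varepsilon)L$. The image of that progression under $\pi$ contains all but at most $\eta s$ points of $X_W$.

Finally, suppose that a progression of length at most $(1-\varepsilon)L$ contains all but at most $cs$ points of $X_W$. For such patterns we use a separate procedure. Guess two indices whose points lie in the progression, and guess their positions in it. Let $T^*$ consist of these two indices, and let $U^*=0$. Guessing the positions of $b$ further points costs $G\le(1-\varepsilon)^b(L)_b$. By (6), these patterns are also few enough. ∎

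We now remove the restrictions on $M$.

**Proposition 11.** For $\varepsilon\in(0,1)$ there are $C,c>0$ such that the following holds for large $s$, for every type and every $\gamma\in(0,1]$. Put
$$E=(2/\gamma)^{CR}\,\frac{s!}{t!}\binom{\max(L,s)}r .$$

(a) There are at most $e^{\varepsilon s}E$ patterns of this type that are $\gamma$-stable.

(b) If $t\le cs$ and $\varepsilon s\le\Delta\le cs^2$, at most $e^{-cs}E$ of them fail to be $(\varepsilon,c)$-regular.

*Proof.* The case $W=0$ is trivial. Otherwise let $I$ be the set of coordinates on which $W$ does not vanish, and put $s'=|I|$. As $\dim W=r-2$, we have $r\le s'\le4r$. We may fix $s'$, at the expense of a factor $s$.

Let $W'$ be $W$ regarded as a pattern on $I$. Each point indexed outside $I$ lies outside the affine span of all the other points. So $W'$ has the same $r$, $\Delta$ and $L$ as $W$, and it is $\gamma$-stable. Every point of $X_{W'}$ lies in a nontrivial quadruple.

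Put $D=\dim X_{W'}=s'-r+1$ and $M=|X_{W'}+X_{W'}|$. Since $1+\Delta/s'\le2R$, we have
$$M\le(D+2R)s' .$$
Choose $\eta$ small in terms of $\varepsilon$, and $q_0$ large in terms of $\eta$. Put $q=D/R$.

**Case 1: $q\ge q_0$.** By Theorem 3, $X_{W'}$ splits into $D+j$ progressions with a common difference, where $0\le j=O(r/\sqrt q)$. Adding the other points as singletons splits $X_W$ into $\rho=t+1+j$ progressions. We have $s-\rho=r-1-j\ge r/2$, as $r\ge D/4$ is large.

Guess the corresponding partition of $[s]$ into $\rho$ ordered lists. The number of choices is
$$\frac{s!}{\rho!}\binom{s-1}{\rho-1}\le\binom s\rho^2(s-\rho)! .$$
The $s-\rho$ steps in these lists are all equal modulo $W$. This gives a known subspace of $W$ of dimension $s-\rho-1$, and so of codimension $j$. At most $4j$ singleton lists therefore belong to $I$, and we can guess $I$ at cost $\sum_{i\le4j}\binom si$.

Finish by applying Lemma 8 to $W'$, using its $(1/s')$-stability and the bound $M\le3Ds'$. This costs at most
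$$(39D^2s')^j\,s^{\min(j,12D)}\le(39D^4s')^j\,s^{12\sqrt s}.$$
The inequality follows by considering $D\le\sqrt s$ and $D>\sqrt s$ separately.

Now $s'\le8(s-\rho)$ and $(s-\rho)!\,(s-\rho)^j\le r!$. Also $\binom s\rho\le\binom st\binom s{j+1}$ and $\binom st r!=s!/t!$. Since $D=qR$ and $j=O(r/\sqrt q)$, for large $q_0$ the total cost is at most
$$e^{\eta s}R^{\eta r}\binom sr\frac{s!}{t!}\ \le\ e^{\eta s}\binom Lr^{\eta}\binom sr\frac{s!}{t!}.\tag{10}$$

As $\binom sr^\eta\le2^{\eta s}$, this is at most $e^{2\eta s}E$, which suffices for (a). Under the hypotheses of (b), we have $\binom sr\le e^{\eta s}$ and $\binom Lr\ge R^r\ge(1+\varepsilon/3)^{s/2}$. Then (10) is at most $e^{2\eta s}(1+\varepsilon/3)^{-s/4}E$, which suffices for (b).

**Case 2: $q<q_0$.** Here $M\le C_0L$, where $C_0=4(q_0+2)$, and so $4M/s'\le4C_0R$. Note that $\frac{s!}{t!}\binom Lr=\binom sr(L)_r$.

Guess $I$, and apply Lemma 8 to $W'$ with $U=0$. Since $\sqrt M\le s'\le4r$, the number of patterns is at most
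$$\binom s{s'}(e^{17}C_0)^r\,\gamma^{-4C_0R}(L)_r.\tag{11}$$
Let $c'\le\varepsilon$ be given by Proposition 10 for $\varepsilon/2$ and $C_0$. Choose $\delta$ small, and then $\delta'$ much smaller than $\delta$ and $c'$.

If $r\le\delta s$, the first two factors in (11) have product at most $e^{\varepsilon s/2}$. If $R\ge\delta's$, their product is at most $2^{CR}$ for large $C$. Either way (a) holds. Neither case occurs in (b) when $c$ is small.

Otherwise $M\le(C_0\delta'/\delta)(s')^2$, so Proposition 10 applies to $W'$. Also $s'-r\le q_0\delta's$, so there are at most $e^{c's/4}\binom sr$ choices for $I$. This gives (a). Under the hypotheses of (b) we have $s-s'\le cs$. So, for small $c$, the pattern $W$ is $(\varepsilon,c)$-regular whenever $W'$ is $(\varepsilon/2,c')$-regular. This gives (b). ∎

## 6. Proof of Theorem 1

Put
$$w(t,\Delta)=n^2\binom nt\binom{\max(L,s)}r,\qquad N=\max_{t\text{ admissible}}w(t,\Delta_t).$$
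We will use the identity $\Delta_t=m-\binom{s+1}2+\binom{r-1}2$. Admissible values satisfy $t\le2K$. For $t\le4K$ we have $t^2/n\le16e^{-\theta}$, so $\binom nt=(1+o(1))n^t/t!$.

### The lower bound

Let $t$ be admissible, and put $L=L_t\le\lceil m/2\rceil$. Choose a progression $P\subset[n]$ of length $L$, in at least $n^2/(8L)$ ways. Then choose $r$ points in $P$ and $t$ points outside it. The resulting set $A$ has
$$|A+A|\le2L-1+tr+\binom{t+1}2\le m .$$
Each $A$ arises at most $s^2L^2$ times, because $P$ is determined by two elements of $A$ and their positions in $P$. Also $\binom{n-L}t=e^{-O(tm/n)}\binom nt$, and $tm/n\le2se^{-\theta}=o(s)$. Hence
$$|\mathcal F|\ge e^{-o(s)}n^2\binom nt\binom{L_t}r .$$

It remains to prove the same bound with $\binom sr$ in place of $\binom{L_t}r$. If $t=o(s)$, then $\binom sr=e^{o(s)}$ and there is nothing to prove. Passing to a subsequence, we may assume $t=\Omega(s)$. Then $K=\Omega(s)$, so $n/s^2\to\infty$.

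Choose a difference $u\le n/s^2$, and choose $t+1$ positive lengths with sum $s$, in $\binom{s-1}t$ ways. Place progressions with these lengths and difference $u$ in $[n]$, one at a time, so that none meets or extends an earlier one. Each has $(1-o(1))n$ possible positions. Their union $A$ has $|A+A|\le(t+2)s-\binom{t+2}2\le m$. Since $u\in A-A$, each $A$ arises at most $s^2(t+1)!$ times. This gives the required bound, and so $|\mathcal F|\ge e^{-o(s)}N$.

### The upper bound

Put $\gamma=\max\{e^{-\sqrt\theta},1/s\}$, so that $\gamma\to0$. Let $\gamma'=\gamma$ if $\gamma>1/s$, and $\gamma'=0$ otherwise.

Let $a=(a_1,\dots,a_s)$ be an ordering of some $A\in\mathcal F$. Its quadruples span a pattern $W_a$ with $\sigma(W_a)\le m$. We assign to $a$ a $\gamma$-stable pattern $W\subset W_a$ as follows.

If $\gamma'=0$, take $W=W_a$. Otherwise, take a subspace $W\subset W_a$ that minimizes $\sigma(W)+\gamma s\dim W$. Minimality implies that $W$ is spanned by the quadruple vectors it contains, and that it is $\gamma$-stable. As $\dim W_a\le s-2$, minimality also gives $\sigma(W)\le m+\gamma st$.

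In both cases the type of $W$ is *feasible*, by which we mean that $0\le t\le s-2$ and
$$0\le\Delta\le\min\Big\{\binom{r-1}2,\ \Delta_t+\gamma'st\Big\}.$$
Feasibility implies $(t+2)s/2\le m+\gamma st$, and hence $t\le4K$.

A pattern of type $(t,\Delta)$ is assigned to at most $n^{t+2}$ orderings, since these lie in $W^\perp$. Give each ordering weight $1/s!$. By Proposition 11(a), the total weight assigned to this type is at most
$$2e^{\varepsilon s}(2/\gamma)^{CR}\,w(t,\Delta).\tag{12}$$
There are at most $s^3$ types, and $\varepsilon$ is arbitrary. So the following lemma completes the proof of Theorem 1.

**Lemma 12.** The following hold uniformly over feasible types.

(i) $w(t,\Delta)\le e^{o(s)}N$.

(ii) For fixed $C$, either $(2/\gamma)^{CR}=e^{o(s)}$, or $(2/\gamma)^{CR}w(t,\Delta)\le e^{-s}N$.

*Proof.* (i) This is immediate if $\gamma't=0$. Otherwise $\gamma=e^{-\sqrt\theta}>1/s$, so $\theta<\log^2s$. Put $u=\lceil4\sqrt\gamma\,t\rceil$. Then $1\le u\le t$ and $\theta u=o(s)$. Since $r+u\ge4\sqrt\gamma\,s$, we have
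$$\Delta_{t-u}=\Delta_t+\frac{u(2r+u-3)}2\ge\Delta-\gamma st+\frac{u(r+u)}4\ge\Delta+\frac{u(r+u)}8 .$$
In particular, $t-u$ is admissible. Put $h=\lfloor\Delta_{t-u}/2\rfloor$ and $\rho=1+h/(r+u)$, so that $\rho\ge\max(1,u/16)$. Then
$$\binom{L_{t-u}}{r+u}=\prod_{i=1}^{r+u}\Big(1+\frac hi\Big)\ge\rho^u\max\Big\{\binom Lr,\ \rho^r\Big\}.$$
Moreover $\binom sr\le e^{o(s)}\rho^r$. This is clear if $t\le s^{2/3}$. Otherwise $u\ge s^{1/6}$, and we use $\binom sr\le\rho^r(1+1/\rho)^s$.

As $n\le e^\theta s^2$ and $u=o(s)$, it follows that
$$\frac{w(t,\Delta)}{w(t-u,\Delta_{t-u})}\le e^{o(s)}\binom nu\rho^{-u}\le e^{o(s)+\theta u}\Big(\frac{16es^2}{u^2}\Big)^u=e^{o(s)}.$$

(ii) We have $\log(1/\gamma)=\min(\sqrt\theta,\log s)$. So the first alternative holds if $R\le\max(\sqrt s,\,s\theta^{-3/4})$. Suppose that $R$ is larger. Feasibility gives $R\le r$, so $L=Rr\ge s$.

Put $u=\lfloor R/2\rfloor$. Then $\Delta-ur\ge2(L-r)-L/2\ge L$. The type $(t+u,\Delta-ur)$ is feasible, and its value of $L$ is at least half the original one. In particular $t+u\le4K$, and $R\le3u\le12K$. Therefore
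$$\frac{w(t+u,\Delta-ur)}{w(t,\Delta)}\ge\Big(\frac n{8K}\Big)^u\frac{(R/2)^{r-u}}{(eR)^r}\ge(2e)^{-s}\Big(\frac{e^\theta}{96}\Big)^u\ge e^{\theta R/4},$$
where we used $\theta R\ge s\theta^{1/4}$. Now apply (i) to the new type, and note that $(2/\gamma)^{CR}\le e^{2CR\sqrt\theta}$. ∎

## 7. Proof of Theorem 2

Now $K=o(s)$, $\theta=o(s)$ and $\theta\to\infty$. For feasible types we have $w(t,\Delta)=e^{o(s)}\binom nt\binom Lr$, and
$$2L\le m+1-ts+\binom t2+\gamma st\le m+1.\tag{13}$$
We prove (a) together with the following claim.

**Claim.** For fixed $\varepsilon>0$, feasible types with $|L/L^*-1|>\varepsilon$ satisfy $w(t,\Delta)\le e^{-\Omega(s)}N$.

By passing to subsequences, we may assume that $K$ is bounded or tends to infinity.

**Bounded $K$.** Here $t=O(1)$, $\lambda\to0$ and $L^*=m/2$. Note that $L_0=\lceil m/2\rceil$. By (3) and (13),
$$w(t,\Delta)\le e^{o(s)}(L/L_0)^r\binom{L_0}s .$$
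Since $w(0,\Delta_0)=e^{o(s)}\binom{L_0}s$, both (a) and the claim follow.

**Unbounded $K$.** Here $L^*/s\to\infty$. Put
$$\Phi(t,L)=t\log(n/K)+(s-t)\log(L/s)+s .$$
Stirling's formula gives $\log w(t,\Delta)\le\Phi(t,L)+o(s)$, with equality up to $o(s)$ when $L/s\to\infty$.

Let $t^*$ be the largest admissible $t$ with $L_t\ge L^*$, and put $w^*=w(t^*,\Delta_{t^*})$. Consecutive values of $L_t$ differ by at most $s$, so $L_{t^*}=L^*+O(s)$. Hence $\log w^*=\Phi(t^*,L^*)+o(s)$, and
$$2L^*=m-t^*s+\binom{t^*}2+O(s).\tag{14}$$
For a feasible type put $x=L/L^*$. Comparing (13) and (14) gives
$$t-t^*\le(2+o(1))(1-x)L^*/s+O(1+\gamma K).$$
We also have the identity
$$\Phi(t,L)-\Phi(t^*,L^*)=(t-t^*)\log\frac{ns}{KL^*}+r\log x.\tag{15}$$
The first logarithm equals $\theta+\log(2\max(1,\lambda))=(1+o(1))\theta$. Moreover, $2L^*\theta/s^2=\min(\lambda,1)$ and $\theta(1+\gamma K)=o(s)$. Therefore
$$\frac1s\log\frac{w(t,\Delta)}{w^*}\le(1+o(1))\min(\lambda,1)(1-x)+(1+o(1))\log x+o(1).$$
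If $\lambda<1$, then $x\le1+o(1)$ by (13). So in all cases the right side is at most
$$-(1+o(1))(x-1-\log x)+o(1).$$
This proves the claim, and shows that $N=e^{o(s)}w^*$.

If $\lambda\le1$, then $t^*=0$ and (a) follows from Theorem 1. If $\lambda>1$, then (14) gives $t^*=(1+o(1))K(1-1/\lambda)+O(1)$. Taking $(t,L)=(0,m/2)$ in (15), we get
$$\log w^*-\log\binom{L_0}s=(1+o(1))(\lambda-1)s-s\log\lambda+o(s).$$
This again gives (a).

**Part (b).** If $K\to2$, then $L^*\sim s$, and the result follows from (F). So, passing to a subsequence, assume that $K\ge2+\Omega(1)$. Then $L^*\ge(1+\Omega(1))s$.

Fix a small $\varepsilon>0$. Consider first the types with $|L/L^*-1|>\varepsilon$. Use the claim, Lemma 12(ii), and (12) with a sufficiently small constant in place of $\varepsilon$. They show that these types carry total weight $e^{-\Omega(s)}N$.

The other feasible types satisfy the hypotheses of Proposition 11(b). By that proposition and Lemma 12, their patterns that are not $(\varepsilon,c)$-regular also carry weight $e^{-\Omega(s)}N$.

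Since $|\mathcal F|\ge e^{-o(s)}N$, almost every ordering $a$ of a member of $\mathcal F$ is assigned an $(\varepsilon,c)$-regular pattern $W$ with $|L/L^*-1|\le\varepsilon$. The linear map $\phi:\mathbf e_i+W\mapsto a_i$ sends $X_W$ bijectively onto $A$, and it sends progressions to progressions. As $\varepsilon$ is arbitrary, this proves the first assertion of (b).

The same argument shows that, almost always, some progression $P$ contains all but $o(s)$ points of $X_W$. The map $\phi$ is injective on $P$. Suppose that a progression $P'$ contains all but $g=o(s)$ elements of $A$. Then $P\cap\phi^{-1}(P')$ is a progression of length at most $|P'|$ that contains all but $o(s)$ points of $X_W$. Regularity gives $|P'|>(1-\varepsilon)L\ge(1-2\varepsilon)L^*$. This proves the second assertion. ∎

## References

1. N. Alon, J. Balogh, R. Morris, W. Samotij, A refinement of the Cameron–Erdős conjecture, *Proc. London Math. Soc.* 108 (2014).
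2. M. Campos, On the number of sets with a given doubling constant, *Israel J. Math.* 236 (2020).
3. M. Campos, M. Collares, R. Morris, N. Morrison, V. Souza, The typical structure of sets with small sumset, *Int. Math. Res. Not.* (2022).
4. M. Campos, M. Coulson, O. Serra, M. Wötzel, The typical approximate structure of sets with bounded sumset, *SIAM J. Discrete Math.* 37 (2023).
5. M. Campos, G. Dahia, J. P. Marciano, Counting sets with given doubling via dimension, arXiv:2609.05384.
6. D. Conlon, J. Fox, H. T. Pham, L. Yepremyan, On the clique number of random Cayley graphs and related topics, arXiv:2412.21194.
7. Z. Dvir, S. Saraf, A. Wigderson, Breaking the quadratic barrier for 3-LCC's over the reals, *Proc. STOC* (2014).
8. G. A. Freiman, *Foundations of a Structural Theory of Set Addition*, Amer. Math. Soc., 1973.
9. W. T. Gowers, B. Green, F. Manners, T. Tao, On a conjecture of Marton, *Ann. of Math.* 201 (2025).
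10. B. Green, Counting sets with small sumset, and the clique number of random Cayley graphs, *Combinatorica* 25 (2005).
11. B. Green, R. Morris, Counting sets with small sumset and applications, *Combinatorica* 36 (2016).
12. D. R. Karger, C. Stein, A new approach to the minimum cut problem, *J. ACM* 43 (1996).
13. D. J. Kleitman, K. J. Winston, On the number of graphs without 4-cycles, *Discrete Math.* 41 (1982).
14. D. Liu, L. Mattos, T. Szabó, On the number of sets with small sumset, arXiv:2407.04492.
15. A. Mudgal, C. Schildkraut, D. Zakharov, Additive energy, Freiman's lemma, and an edge-isoperimetric problem on the boolean cube, arXiv:2611.04644.
16. I. Z. Ruzsa, Sum of sets in several dimensions, *Combinatorica* 14 (1994).
17. X. Shao, On an almost all version of the Balog–Szemerédi–Gowers theorem, *Discrete Analysis* 2019:12.
18. Y. V. Stanchescu, The structure of $d$-dimensional sets with small sumset, *J. Number Theory* 130 (2010).
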